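\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Hbb}{\mathbb{H}}
\newcommand{\Hn}{\Hbb^n}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{MainTheorem}{Theorem}

\title{Spectral gap and $L^p$-estimates for Riesz transforms on forms in
hyperbolic manifolds with a low-dimensional fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By means of random crumpled embeddings of Coxeter groups in the Poincar\'e
space $\Hn$, it is shown that a complete hyperbolic $n$-manifold whose
fundamental group has cohomological dimension $d\le\frac n2-1$ satisfies
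$\lambda_0\ge c(n-1)^2$, with $c>0$ depending only on $d$. In particular, for
all $n\ge4$ the limit set of a Schottky group in $\Hn$ has dimension at most
$(1-c)(n-1)$, with $c$ absolute. A uniform gap for free groups was known in
even dimensions, with a constant depending on $n$. As a consequence, the
de Rham Laplacian of such a manifold is an isomorphism in the scale of Sobolev
spaces $H^s_{m,p}$ of $m$-forms whenever $m\,pp'<4c(n-1)$.

{\bf Mathematics Subject Classification}: 58J50, 30F40, 53C21, 20F55

{\bf Key words}: Hodge-de Rham laplacian, Riesz transforms, Kleinian groups,
critical exponent, $\ell^2$-homology
\end{abstract}

\section{Statement of results and preliminaries}

{\bf 1.1.} This paper deals with the Hodge-de Rham Laplacian $\Delta$ of a
complete hyperbolic manifold $M=\Gamma\backslash\Hn$. Let $\dcal_m(M)$ be the
space of smooth compactly supported $m$-forms. For $1<p<\infty$ and an integer
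$s\ge0$, let $H^s_{m,p}(M)$ be its completion in the norm
$\|\eta\|_{p,s}=\sum_{i\le s}\|\nabla^{(i)}\eta\|_p$. We write $p'$ for the
conjugate exponent. Bruna \cite{Br} proved that for $M=\Hn$ and
$m<\frac{n-1}2$, the operator $\Delta\colon H^{s+2}_{m,p}\to H^s_{m,p}$ is an
isomorphism in a range of $p$ which can be written
\begin{equation}\label{range}
 m(n-1-m)\,pp'<(n-1)^2 .
\end{equation}
On a quotient this may fail already for functions, because the bottom of the
spectrum
\[
 \lambda_0(M)=\inf_{0\ne\varphi\in\dcal_0(M)}
 \|\nabla\varphi\|_2^2\big/\|\varphi\|_2^2
\]
may vanish. Our aim is to show that a hypothesis on the \emph{abstract} group
$\Gamma$ is enough to rule this out, and to recover \eqref{range} up to a
constant factor.

We say that $\Gamma$ satisfies $(D_l)$ if its cohomological dimension over
$\Rbb$ is at most $l$ and $H_l(\Gamma;\ell^2\Gamma)=0$. The second condition
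is the vanishing of the top $\ell^2$-Betti number, and it is automatic if the
dimension is less than $l$. Free groups and surface groups satisfy $(D_2)$.
The main results are:

\begin{MainTheorem}\label{A}
For every $l\ge2$ there is $c_l>0$ with the following property. If $n\ge2l$
and $M$ is a complete hyperbolic $n$-manifold whose fundamental group satisfies
$(D_l)$, then
\[
 \lambda_0(M)\ge c_l\,(n-1)^2 .
\]
\end{MainTheorem}

\begin{MainTheorem}\label{B}
Under the same hypotheses, $\Delta$ is a topological isomorphism from
$H^{s+2}_{m,p}(M)$ to $H^s_{m,p}(M)$ for all $s\ge0$ whenever
\[
 \min(m,n-m)\,pp'<4c_l\,(n-1).
\]
The norm of the inverse is bounded in terms of $l,n,m,p,s$ only. In particular
the Riesz transforms $\nabla^{(i)}\Delta^{-1}$, $i\le2$, are bounded in $L^p$.
\end{MainTheorem}

No finite generation, geometric finiteness or bound on the injectivity radius
is assumed. For $m=0$ the range in Theorem~\ref{B} is $1<p<\infty$. The order
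of magnitude in Theorem~\ref{A} is optimal, since
$\lambda_0(\Hn)=\frac14(n-1)^2$; in particular $c_l\le\frac14$. For free groups
and surface groups the restriction $n\ge4$ is necessary, because the infinite
cyclic cover of a fibered hyperbolic $3$-manifold of finite volume has
$\lambda_0=0$.

Let $\delta(\Gamma)$ be the critical exponent of $\Gamma$. One has
$\lambda_0=\delta(n-1-\delta)$ when $\delta\ge\frac{n-1}2$ \cite{Su}, so
Theorem~\ref{A} gives
\[
 \delta(\Gamma)\le(1-c_l)(n-1).
\]
For convex cocompact groups $\delta$ is the Hausdorff dimension of the limit
set. Thus, for $n\ge4$, \emph{the limit set of any Schottky group, or of any
convex cocompact surface group, has codimension at least $c_2(n-1)$ in
$S^{n-1}$}.

The search for such gaps goes back to Phillips and Sarnak \cite{PS} ($n\ge4$)
and Doyle \cite{Do} ($n=3$), who bounded $\lambda_0$ from below for
\emph{classical} Schottky groups, those defined by disjoint round balls.
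Bowen \cite{Bo} found that $\ell^2$-Betti numbers give a bound for all discrete
free groups, and for many other residually finite groups, provided that $n\ge4$
is \emph{even}. His constant comes from a compactness argument and depends on
$n$. The parity is needed because $\Hn$ carries $L^2$ harmonic forms only in
the degree $m=\frac n2$. As far as we know, the case of odd $n$ had remained
open, even for Schottky groups, and no bound growing with $n$ was known for
general free groups. It is the growth in $n$ that lets us reach forms of
positive degree. For the $L^2$ theory of forms on hyperbolic manifolds see
\cite{BG} and \cite{CP}, where the spectrum is bounded in terms of
$\delta(\Gamma)$; for the $L^p$ spectrum of $\Hn$ see \cite{CL}.

Our method is to test $M$ against an auxiliary group $\Lambda$ with a non-zero
$l$-th $\ell^2$-Betti number, which need not be a lattice of $\Iso(\Hn)$. In
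section~2 we show that if $\Lambda$ admits an invariant random proper map into
$\Hn$ with Lipschitz constant $\varepsilon$, then
$\lambda_0(M)\ge\mathrm{const}\cdot n/\varepsilon^2$. The count of dimensions
used there is in the manner of Cheeger-Gromov \cite{CG} and Gaboriau \cite{Ga},
and the idea of opposing Betti numbers to small boundaries is Bowen's. A
lattice of a totally geodesic $\Hbb^{2l}$ already settles the odd dimensions.
In section~3 we construct maps with $\varepsilon\simeq n^{-1/2}$, by crumpling
a right-angled Coxeter group at random along its walls. This is related to
bending \cite{JM}, to the deformations of \cite{MP} in infinite dimensions, and
to Kapovich's groups with Margulis constant $O(n^{-1/2})$ (see \cite{Be}).
Section~4 contains the proofs of the two theorems. The passage from the first
to the second uses the Riesz kernel of \cite{Br}.

\vspace{.6cm}

\noindent{\bf 1.2.} We fix here some notation. We use the hyperboloid model:
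$\Hn$ is a sheet of $\{\la x,x\ra=-1\}$ in a Lorentz space of signature
$(n,1)$, and $\cosh d(x,y)=-\la x,y\ra$. A subspace is \emph{spacelike} if the
form is positive definite on it, and we then write $\|v\|^2=\la v,v\ra$. Let
$G=\Iso(\Hn)$, let $o$ be a base point, and let $K$ be its stabilizer. The
group $G$ is unimodular.

A function $\varphi\in\dcal_0(M)$ is regarded as a right $K$-invariant function
on $\Gamma\backslash G$. Then
\begin{equation}\label{move}
 \|\varphi(\,\cdot\,g)-\varphi\|_2\le
 n^{-1/2}\,d(o,go)\,\|\nabla\varphi\|_2,\qquad g\in G .
\end{equation}
Indeed, by $K$-invariance we may take $g=\exp(tX)$, a translation of length $t$
along a geodesic through $o$. The left side is at most $t\|X\varphi\|_2$, and
averaging over $K$ gives $\|X\varphi\|_2^2=\frac1n\|\nabla\varphi\|_2^2$.

For a countable group $\Lambda$, let $B_j(\Lambda)$ be the real vector space
with basis $\Lambda^{j+1}$, with the usual boundary operator $\partial$. This
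is a free resolution of $\Rbb$ over $\Rbb\Lambda$. For an
$\Rbb\Lambda$-module $C$ we put $C^{(2)}=\ell^2\Lambda\otimes_{\Rbb\Lambda}C$.
Thus $B_j^{(2)}(\Lambda)$ consists of the square-summable chains supported on
finitely many $\Lambda$-orbits of tuples. Equivariant maps extend to these
spaces. We use repeatedly that any two projective resolutions are equivariantly
homotopy equivalent.

\section{Square-summable cycles and the bottom of the spectrum}

\noindent{\bf 2.1.} In this section $\Gamma\subset G$ is discrete and satisfies
$(D_l)$. The hypothesis enters only through the following lemma, which says
that cycles can be filled \emph{near their support}.

\begin{lemma}\label{fill}
For every $R_0$ there is $R_1$ such that the following holds. Let
$E\subset\Gamma$, and let $c\in B_l^{(2)}(\Gamma)$ be a cycle supported on
tuples $(\gamma_0,\dots,\gamma_l)$ with $\gamma_0\in E$ and
$d(\gamma_0o,\gamma_io)\le R_0$. Then $c=\partial w$ with
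$w\in B^{(2)}_{l+1}(\Gamma)$, and for each tuple in the support of $w$ there is
$\gamma\in E$ such that all its entries $\gamma'$ satisfy
$d(\gamma o,\gamma'o)\le R_1$.
\end{lemma}

\begin{proof}
Let $P_*$ be a projective resolution of length at most $l$. Take equivariant
chain maps $u\colon B_*\to P_*$, $v\colon P_*\to B_*$ and an equivariant
homotopy $h$ with $1-vu=\partial h+h\partial$. The cycle $uc\in P_l^{(2)}$
vanishes, because $P_{l+1}=0$ and $H_l(\Gamma;\ell^2\Gamma)=0$. Hence
$c=\partial hc$. There are finitely many tuples $(1,\gamma_1,\dots,\gamma_l)$
with $d(o,\gamma_io)\le R_0$, and their images under $h$ involve finitely many
elements $\gamma'$. Let $R_1$ be the largest $d(o,\gamma'o)$.
\end{proof}

Let now $\Lambda$ be a group acting freely and cocompactly on a contractible
simplicial complex, with real chain complex $C_*$. Each $C_j$ is a free module
of finite rank $n_j$. We denote a basis by $\{e_i\}$, whatever the degree, so
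that the $xe_i$, $x\in\Lambda$, form an orthonormal basis of $C_j^{(2)}$. Let
$P_j$ now denote the orthogonal projection of $C_j^{(2)}$ on the closure of
$\partial C_{j+1}^{(2)}$, and let $d_j=\sum_i\la P_je_i,e_i\ra$. The
$\ell^2$-Betti numbers of $\Lambda$ are (see \cite{Lu})
\begin{equation}\label{betti}
 b_j^{(2)}(\Lambda)=n_j-d_j-d_{j-1}.
\end{equation}
Fix an equivariant chain equivalence $\alpha\colon C_*\to B_*(\Lambda)$. Fix
also a finite set $T\subset\Lambda$, containing $1$, such that for each basis
element $e_i$ of $C_l$ the entries of $\alpha e_i$ lie in $T$, and
$\partial e_i$ is a combination of the $te_{i'}$ with $t\in T$. Finally, let
$|\cdot|$ be a symmetric subadditive length function on $\Lambda$ with finite
balls.

\begin{lemma}\label{bound}
Given $\rho,\varepsilon>0$ there is $R$ with the following property. Let
$F\subset\Lambda$, and let $f\colon F\to\Hn$ take values within distance $\rho$
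of $\Gamma o$. Assume that $d(f(x),f(y))\le\varepsilon|x^{-1}y|$, and that for
some $N$
\begin{equation}\label{unif}
 d(f(x),f(y))\le R\ \Longrightarrow\ |x^{-1}y|\le N,\qquad x,y\in F .
\end{equation}
Then every cycle $z\in C_l^{(2)}$ supported on $\{xe_i:xT\subset F\}$ belongs
to $\partial C_{l+1}^{(2)}$.
\end{lemma}

\begin{proof}
Put $R_0=2\rho+\varepsilon\max_{t,t'\in T}|t^{-1}t'|$, take $R_1$ from
Lemma~\ref{fill}, and let $R=2\rho+4R_1$. Choose $\psi\colon F\to\Gamma$ with
$d(f(x),\psi(x)o)\le\rho$. By \eqref{unif} the fibers of $\psi$ have bounded
cardinality. The cycle $c=\alpha z$ is supported on tuples contained in sets
$xT\subset F$. Therefore $\psi_*c$ is square-summable and satisfies the
hypotheses of Lemma~\ref{fill} with $E=\psi(F)$. Write $\psi_*c=\partial w$ as
in that lemma.

For each $\gamma$ with $d(\gamma o,Eo)\le R_1$ choose $\vartheta(\gamma)\in F$
with $d(\gamma o,\psi(\vartheta(\gamma))o)\le R_1$. The fibers of $\vartheta$
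have bounded cardinality too. If $\gamma,\gamma'$ are entries of one tuple in
the support of $w$, then $d(f(\vartheta\gamma),f(\vartheta\gamma'))\le R$. By
\eqref{unif}, $\vartheta_*w\in B_{l+1}^{(2)}(\Lambda)$, and its boundary is
$(\vartheta\psi)_*c$.

Again by \eqref{unif}, $x'=\vartheta\psi(x)$ satisfies $|x^{-1}x'|\le N$. So the
prism operator
\[
 (x_0,\dots,x_l)\mapsto\sum_i(-1)^i(x_0,\dots,x_i,x_i',\dots,x_l')
\]
sends $c$ to an element of $B^{(2)}_{l+1}(\Lambda)$ with boundary
$(\vartheta\psi)_*c-c$. Hence $\alpha z$ is a boundary in
$B_*^{(2)}(\Lambda)$. Since $\alpha$ is an equivariant homotopy equivalence,
$z$ is a boundary in $C_*^{(2)}$.
\end{proof}

\vspace{.3cm}

\noindent{\bf 2.2.} A \emph{cocycle} of $\Lambda$ in $G$ consists of a
measure-preserving action of $\Lambda$ on a standard probability space
$(\Omega,\nu)$, together with elements $D_\omega(x)\in G$, measurable in
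$\omega$, such that
\[
 D_\omega(xy)=D_\omega(x)\,D_{x^{-1}\omega}(y).
\]
We call it \emph{$\varepsilon$-Lipschitz} if
$d(o,D_\omega(x)o)\le\varepsilon|x|$ for all $\omega,x$. We call it
\emph{proper} if, for almost every $\omega$, $d(o,D_\omega(x)o)\to\infty$ as
$|x|\to\infty$.

\begin{theorem}\label{gap}
Assume $b=b_l^{(2)}(\Lambda)>0$. There is $\eta>0$, depending only on
$\Lambda$, $l$ and $|\cdot|$, such that if $\Lambda$ has a proper
$\varepsilon$-Lipschitz cocycle in $\Iso(\Hn)$, then
\[
 \lambda_0(\Gamma\backslash\Hn)\ge\eta\,n\,\varepsilon^{-2}
\]
for every discrete $\Gamma$ satisfying $(D_l)$.
\end{theorem}

\begin{proof}
Let $Y=\Omega\times\Gamma\backslash G$, and let $\mu$ be the product of $\nu$
and the invariant measure. The formula
$(\omega,\Gamma g)\cdot x=(x^{-1}\omega,\Gamma gD_\omega(x))$ defines a right
action of $\Lambda$ which preserves $\mu$. We claim that for every compact
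$A\subset\Gamma\backslash G$ the set $\mathbf F=\Omega\times A$ satisfies
\begin{equation}\label{iso}
 \sum_{t\in T}\mu(\mathbf F\setminus\mathbf Ft^{-1})\ge
 \frac b{n_l}\,\mu(\mathbf F).
\end{equation}

Choose $\rho$ with $d(go,\Gamma o)\le\rho$ whenever $\Gamma g\in A$, and take
$R$ from Lemma~\ref{bound}. Let $\Omega_N$ be the set of $\omega$ such that
$d(o,D_\omega(x)o)>R$ for all $|x|>N$. By properness $\nu(\Omega_N)\to1$, so it
is enough to prove \eqref{iso} for $\mathbf F=\Omega_N\times A$.

For $y=(\omega,\Gamma g)$ put $F_y=\{x\in\Lambda:y\cdot x\in\mathbf F\}$ and
$f(x)=gD_\omega(x)o$. Since
\[
 d(f(x),f(x'))=d\big(o,D_{x^{-1}\omega}(x^{-1}x')o\big)
\]
and $x^{-1}\omega\in\Omega_N$ for $x\in F_y$, Lemma~\ref{bound} applies to $f$
on $F_y$.

Consider measurable fields of operators $U_y$ between the spaces $C_j^{(2)}$
which are equivariant, that is, $U_{y\cdot x}=x^{-1}U_yx$. For a positive field
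put $\tau(U)=\int_Y\sum_i\la U_ye_i,e_i\ra\,d\mu$. We have
$\la U_ye_i,xe_{i'}\ra=\la U_{y\cdot x}x^{-1}e_i,e_{i'}\ra$. Squaring, summing
over $x,i,i'$ and integrating gives $\tau(U^*U)=\tau(UU^*)$.

Let $Q_y$ be the projection of $C_l^{(2)}$ on the closed span of
$\{xe_i:xT\subset F_y\}$, and let $U_y$ be the partial isometry in the polar
decomposition of $\partial Q_y$. These fields are equivariant. The projection
$Q_y-U_y^*U_y$ has as range the cycles in the range of $Q_y$. By
Lemma~\ref{bound} it is dominated by $P_l$. The projection $U_yU_y^*$ is
dominated by $P_{l-1}$. By the choice of $T$, the ranges of both are supported
on $\{xe_i:x\in F_y\}$, so their diagonal entries at $e_i$ vanish unless
$y\in\mathbf F$. Therefore, using \eqref{betti},
\begin{align*}
 n_l\,\mu\Big(\bigcap_{t\in T}\mathbf Ft^{-1}\Big)=\tau(Q)
 &=\tau(Q-U^*U)+\tau(UU^*)\\
 &\le(d_l+d_{l-1})\,\mu(\mathbf F)=(n_l-b)\,\mu(\mathbf F).
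\end{align*}
This proves \eqref{iso}.

Let now $\varphi\in\dcal_0(M)$, regarded as a function on $Y$, and put
$\varphi_t(y)=\varphi(y\cdot t)$. Apply \eqref{iso} to
$A=\{\varphi^2\ge\lambda\}$ and integrate over $\lambda>0$. Since $\varphi^2$
and $\varphi_t^2$ have the same integral,
\[
 \frac b{n_l}\|\varphi\|_2^2\le\sum_{t\in T}\int_Y(\varphi^2-\varphi_t^2)_+
 =\frac12\sum_{t\in T}\int_Y|\varphi^2-\varphi_t^2|
 \le\|\varphi\|_2\sum_{t\in T}\|\varphi-\varphi_t\|_2 .
\]
By \eqref{move},
$\|\varphi-\varphi_t\|_2\le n^{-1/2}\varepsilon|t|\,\|\nabla\varphi\|_2$. The
theorem follows with $\eta=b^2\big(n_l\sum_{t\in T}|t|\big)^{-2}$.
\end{proof}

\section{Crumpled embeddings of Coxeter groups in $\Hn$}

\noindent{\bf 3.1.} Let $I$ be the vertex set of a finite simple graph, and
write $i\sim j$ for adjacency. The associated right-angled Coxeter group $W$ is
generated by $I$, with the relations $i^2=1$, and $ij=ji$ for $i\sim j$. We
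denote by $|x|$ the word length. We say that the graph, or $W$, \emph{has no
squares} if there is no induced cycle of length four. For standard facts on
these groups we refer to \cite{Da}.

We use a theorem of Januszkiewicz and \'Swi\c atkowski \cite{JS1,JS2}:
\emph{in every dimension there is a closed oriented pseudomanifold with a flag
triangulation whose $1$-skeleton has no squares}. For $l=2$ we only need the
case of dimension one, where a pentagon will do. The next lemma is then a known
property of thick buildings (see \cite{Dy}), whose short proof we include.

\begin{lemma}\label{group}
For every $l\ge2$ there is an infinite right-angled Coxeter group without
squares whose commutator subgroup $\Lambda$ acts freely and cocompactly on a
contractible simplicial complex and has $b_l^{(2)}(\Lambda)>0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a complex as above of dimension $l-1$, with $N$ vertices, and
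let $q=2^h>N+1$. Replace each vertex $v$ by a complete graph on $h$ vertices,
and join two such graphs completely when the vertices are adjacent. The new
graph has no squares, because two vertices over the same $v$ are adjacent and
have the same other neighbours. Its Coxeter group $W$ is the graph product of
the groups $A_v=(\Zbb/2)^h$.

Put $A_\sigma=\prod_{v\in\sigma}A_v$ for $\sigma\in\Sigma\cup\{\emptyset\}$.
The order complex $X$ of the cosets $xA_\sigma$ is the Davis realization of a
right-angled building. It has dimension $l$ and is contractible
\cite[Ch.~18]{Da}. The $A_\sigma$ inject in the finite abelianization of $W$,
so $\Lambda$ acts freely and cocompactly on $X$.

Let $c$ be the cone, with apex $A_\emptyset$, over the barycentric subdivision
of the fundamental cycle of $\Sigma$. The translates $xc$ have disjoint
supports, and each simplex of $\partial c$ has as stabilizer one of the $A_v$.
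Let $\ell(x)$ be the least number of factors from $\bigcup A_v$ needed to write
$x$, and put $u(x)=(1-q)^{-\ell(x)}$. In each coset $xA_v$ there is one
shortest element, and the other $q-1$ are longer by one. So $u$ has sum zero on
each such coset, and $\sum_xu(x)\,xc$ is a cycle. It is square-summable, since
$\sum u(x)^2\le\sum_t(N/(q-1))^t$. A non-zero $\ell^2$-cycle of top dimension
gives $b_l^{(2)}(\Lambda)>0$.
\end{proof}

\vspace{.3cm}

\noindent{\bf 3.2.} From now on $W$ is infinite and has no squares. We do not
try to realize $W$ as a reflection group. We only need a bounded configuration
of subspaces in which the walls that should be disjoint are disjoint, and this
always exists.

\begin{lemma}\label{sub}
There are a Lorentz space $V_0$ and spacelike subspaces $U_i\subset V_0$,
$i\in I$, such that $U_i\perp U_j$ if $i\sim j$, while $U_i+U_j$ contains a
timelike vector if $i\ne j$ and $i\not\sim j$.
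\end{lemma}

\begin{proof}
Let $\mathcal P$ be the non-empty set of pairs $P=\{i,j\}$ of distinct
non-adjacent vertices. Let $V_0$ have basis $v_{P,i}$, where
$i\in P\in\mathcal P$. For a small $\epsilon>0$ and $P=\{i,j\}$ put
\[
 \la v_{P,i},v_{P,i}\ra=1-\epsilon^2,\qquad
 \la v_{P,i},v_{P,j}\ra=-1-\epsilon^2 .
\]
For each unordered pair $P\ne P'$ there are $i\in P$ and $i'\in P'$, possibly
equal, with $i\not\sim i'$; otherwise $P\cup P'$ would be a square. Choose one
such couple and put $\la v_{P,i},v_{P',i'}\ra=-8\epsilon^2$. Declare the other
three products between $P$ and $P'$ to be zero.

Consider the basis $S_P=\frac12(v_{P,i}-v_{P,j})$,
$T_P=\frac1{2\epsilon}(v_{P,i}+v_{P,j})$. We have $\la S_P,S_P\ra=1$,
$\la T_P,T_P\ra=-1$ and $\la T_P,T_{P'}\ra=-2$ for $P\ne P'$. All other
products are $O(\epsilon)$. As $\epsilon\to0$ the Gram matrix tends to
$\mathrm{Id}\oplus(\mathrm{Id}-2J)$, where all entries of $J$ are $1$. This
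matrix is non-degenerate with exactly one negative eigenvalue, so $V_0$ is
Lorentzian for small $\epsilon$.

Let $U_i$ be the span of the $v_{P,i}$, $P\ni i$. Their Gram matrix tends to
the identity, so $U_i$ is spacelike. By construction $U_i\perp U_j$ for
$i\sim j$, and $T_P\in U_i+U_j$ for $P=\{i,j\}$.
\end{proof}

Fix a unit timelike vector $o\in V_0$. Put $H(x)=-\la x,o\ra$, and let $\Pi_i$
be the orthogonal projection of $V_0$ on $U_i$. The set
$\mathcal C=\{x\in V_0:\la x,x\ra\le0,\ H(x)=1\}$ is compact, and no point of
it is orthogonal to a timelike vector. Let $r-1$ be the largest size of a
complete subgraph. Every reduced word $i_1\cdots i_r$ contains two distinct
non-adjacent letters. Hence there is $a_0>0$ such that, for all these words,
\begin{equation}\label{window}
 \sum_{t=1}^r\|\Pi_{i_t}x\|^2\ge a_0,\qquad x\in\mathcal C .
\end{equation}
In the rest of this section the constants $C$ depend only on $W$ and on these
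choices.

\vspace{.6cm}

\noindent{\bf 3.3.} Given a large $n$, let $k\simeq n$ be the largest integer
for which the orthogonal sum
\[
 V=V_0\oplus\bigoplus_{i\in I}(U_i\otimes\Rbb^k)
\]
has dimension at most $n+1$. We add a Euclidean summand to make the dimension
$n+1$, and take $\Hn\subset V$ through $o$. Let $0<\theta<1$ and
$\theta'=\sqrt{1-\theta^2}$. For $i\in I$ and a unit vector $e\in\Rbb^k$, let
$g_{i,e}\in G$ be the involution equal to $-1$ on the spacelike subspace
\[
 \{\theta v+\theta'\,v\otimes e:\ v\in U_i\}
\]
and to $1$ on its orthogonal complement. If $i\sim j$ then $g_{i,e}$ and
$g_{j,e'}$ commute for all $e,e'$, because the two subspaces are orthogonal.

For $x\in\Hn$ write $x=x_0+x_1$, with $x_0\in V_0$ and $x_1\perp V_0$. Put
$a=\Pi_ix_0$, and define $b\in U_i$ by $\la b,v\ra=\la x,v\otimes e\ra$ for
$v\in U_i$. Then
\begin{equation}\label{step}
 (g_{i,e}x)_0=x_0-2\theta^2a-2\theta\theta'b .
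\end{equation}
With $H=H(x)=\cosh d(o,x)$ we have $x_0/H\in\mathcal C$, $\|a\|\le CH$ and
$\|b\|\le\|x_1\|\le H$. Taking $x=o$ gives
$\cosh d(o,g_{i,e}o)=1+2\theta^2\|\Pi_io\|^2$, whence
\begin{equation}\label{short}
 d(o,g_{i,e}o)\le C\theta .
\end{equation}

Let $\mathcal R$ be the set of conjugates in $W$ of the generators, that is,
the set of walls. Let $\omega=(\omega_\rho)_{\rho\in\mathcal R}$ be a family of
unit vectors of $\Rbb^k$, and let $W$ act on such families by
$(x^{-1}\omega)_\rho=\omega_{x\rho x^{-1}}$. For a word $x=i_1\cdots i_L$ put
$\rho_t=i_1\cdots i_{t-1}i_ti_{t-1}\cdots i_1$ and
\begin{equation}\label{D}
 D_\omega(x)=g_{i_1,\omega_{\rho_1}}\cdots g_{i_L,\omega_{\rho_L}} .
\end{equation}
This depends only on the element $x$. Indeed, inserting $ii$ inserts the square
of an involution, and exchanging two commuting letters exchanges two commuting
factors. The cocycle identity is clear. We take the $\omega_\rho$ independent
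and uniformly distributed in $\{\pm k^{-1/2}\}^k$, which defines an invariant
probability $\nu$.

\begin{theorem}\label{crumple}
There are $n_0$ and $C$, depending only on $W$, such that for $n\ge n_0$ and a
suitable $\theta$ the cocycle \eqref{D} is proper and
$Cn^{-1/2}$-Lipschitz.
\end{theorem}

\begin{proof}
We will take $\theta^2=B'/k$ with $B'$ a constant, so the Lipschitz bound
follows from \eqref{short}. For properness we use the function
\[
 \Psi(x)=-\la x_0,x_0\ra+\beta H(x)^2,\qquad 0<\beta\le1,
\]
which satisfies $\beta H^2\le\Psi\le2H^2$ on $\Hn$. Put
\[
 Q_i(x)=\frac{4\|\Pi_ix_0\|^2+4\beta H(x)\la\Pi_ix_0,o\ra}{\Psi(x)} .
\]
By \eqref{window} we can fix $\beta$, depending only on $W$, so small that
\begin{equation}\label{Q}
 \sum_{t=1}^rQ_{i_t}(x)\ge a_0
\end{equation}
for all $x$ and all reduced words of length $r$. Each $Q_i$ is a bounded
Lipschitz function of $x_0/H\in\mathcal C$.

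We first estimate one step. Let $x'=g_{i,e}x$ and $y=x_0'-x_0\in U_i$. By
\eqref{step},
\begin{align*}
 \Psi(x')-\Psi(x)&=-2\la a,y\ra-2\beta H\la y,o\ra+O(\|y\|^2)\\
 &=\theta^2Q_i(x)\Psi(x)+4\theta\theta'\la a+\beta H\Pi_io,b\ra
 +O(\theta^4H^2+\theta^2\|b\|^2).
\end{align*}
The quotient $\xi$ of this by $\Psi(x)$ is $O(\theta^2+\theta\|b\|/H)$. For
small $\theta$ we may use $\log(1+\xi)\ge\xi-\xi^2$, and we get
\begin{equation}\label{log}
 \log\frac{\Psi(x')}{\Psi(x)}\ge\theta^2Q_i(x)+\theta\la w,b\ra
 -C\theta^2\frac{\|b\|^2}{H^2}-C\theta^4 ,
\end{equation}
where $w\in U_i$ does not depend on $e$ and $\|w\|\le C/H$.

Now let $e$ be random, with $x$ fixed. The variable $\la w,b\ra$ is a linear
form in $e$ of norm at most $\|w\|\,\|x_1\|\le C$. So
$\Ebb\,\exp(t\la w,b\ra)\le\exp(Ct^2/k)$ for all real $t$. The variable
$\|b\|^2/H^2$ lies in $[0,1]$ and has mean at most $1/k$. By convexity,
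$\Ebb\,\exp(t\|b\|^2/H^2)\le1+\exp(t)/k$ for $t>0$. Put
\[
 B=\frac{2r(2+\log|I|)}{a_0},\qquad\kappa=B/\theta^2 .
\]
From \eqref{log} and the Cauchy-Schwarz inequality,
\[
 \Ebb\Big[\frac{\Psi(x')^{-\kappa}}{\Psi(x)^{-\kappa}}\Big]\exp(BQ_i(x))
 \le\exp\Big(\frac{CB^2}{k\theta^2}+CB\theta^2\Big)
 \Big(1+\frac{\exp(2CB)}k\Big)^{1/2}.
\]
Choose $B'=2CB^2$, with $C$ the constant in this formula, and $\theta^2=B'/k$.
For all large $k$ the right side is then at most $\exp(1)$.

Let $u=i_1\cdots i_L$ be a reduced word. The walls $\rho_1,\dots,\rho_L$ are
distinct, so the vectors $\omega_{\rho_t}$ are independent. Put $x^0=o$ and
$x^t=g_{i_t,\omega_{\rho_t}}x^{t-1}$, so that $x^L=D_\omega(u)^{-1}o$. By the
last estimate,
\[
 \Psi(x^t)^{-\kappa}\exp\Big(B\sum_{j\le t}Q_{i_j}(x^{j-1})-t\Big)
\]
is a supermartingale. By \eqref{step}, the point $x_0/H$ moves by $O(\theta)$
at each step. Hence, for $k$ large, \eqref{Q} shows that every block of $r$
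consecutive steps contributes at least $a_0/2$ to the sum in the exponent. The
whole sum is thus at least $\frac{a_0L}{2r}-C$. With our choice of $B$ this
gives
\[
 \Ebb\,\Psi\big(D_\omega(u)^{-1}o\big)^{-\kappa}\le C\,|I|^{-L}\exp(-L).
\]
There are at most $|I|^L$ elements of length $L$. Therefore
$\sum_{u\in W}\Psi(D_\omega(u)^{-1}o)^{-\kappa}$ is finite almost surely.
Since $\Psi(D_\omega(u)^{-1}o)\le2\cosh^2d(o,D_\omega(u)o)$, the cocycle is
proper.
\end{proof}

\section{Proof of the main theorems}

\noindent{\bf 4.1.} We prove Theorem~\ref{A}. Take $W$ and $\Lambda$ from
Lemma~\ref{group}, and restrict to $\Lambda$ the word length of $W$ and the
cocycle of Theorem~\ref{crumple}. Theorem~\ref{gap} gives
$\lambda_0(M)\ge c\,n^2$ for $n\ge n_0$, where $c$ and $n_0$ depend only on
$l$.

For $2l\le n<n_0$ we use instead the fundamental group $\Lambda$ of a closed
oriented hyperbolic $2l$-manifold, with the length $|x|=d(o,xo)$. Since
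$\Hbb^{2l}$ carries non-zero $L^2$ harmonic $l$-forms,
$b_l^{(2)}(\Lambda)>0$ \cite[Theorem 1.62]{Lu}. The inclusion
$\Lambda\subset\Iso(\Hbb^{2l})\subset\Iso(\Hn)$ is a proper $1$-Lipschitz
cocycle, with $\Omega$ a point. Theorem~\ref{gap} gives
$\lambda_0(M)\ge\eta n\ge(\eta/n_0)\,n^2$. This completes the proof.\qed

\vspace{.6cm}

\noindent{\bf 4.2.} Theorem~\ref{B} follows from Theorem~\ref{A} and the next
proposition. Indeed, put $\bar m=\min(m,n-m)$. The hypothesis of
Theorem~\ref{B} gives $\bar m<\frac{n-1}4$, because $pp'\ge4$, and it gives
$\bar m(n-1-\bar m)<4c_l(n-1)^2/pp'$. Observe that for $M=\Hn$ the condition in
the proposition is exactly \eqref{range}.

\begin{proposition}\label{Lp}
Let $M$ be a complete hyperbolic manifold of dimension $n\ge3$. Assume that
$\bar m<\frac{n-1}2$ and
\[
 \sigma=\frac{4\lambda_0(M)}{pp'}-\bar m(n-1-\bar m)>0 .
\]
Then $\Delta\colon H^{s+2}_{m,p}(M)\to H^s_{m,p}(M)$ is an isomorphism, and its
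inverse has norm at most $C(n,m,p,s)(1+\sigma^{-1})$.
\end{proposition}

\begin{proof}
By \cite[Theorem 3.1 and (21)]{Br} there is a doubly isometry-invariant kernel
$k_m(x,y)$ on $\Hn$ whose operator is a two-sided inverse of $\Delta$ on
$\dcal_m(\Hn)$. With $d=d(x,y)$, it satisfies $|k_m|=O(d^{2-n})$ for $d\le1$
and $|k_m|=O(e^{-(n-1-\bar m)d})$ for $d\ge1$. Let $\Delta_0$ be the Laplacian
on functions and $\lambda=\bar m(n-1-\bar m)$. The positive Green function of
$\Delta_0-\lambda$ on $\Hn$ has exactly these two orders of magnitude, so it
dominates a multiple of $|k_m|$.

For $\eta\in\dcal_m(M)$ define $L\eta$ by integrating $k_m$ against the lift
$\tilde\eta$. The heat kernel of $M$ is the sum over $\Gamma$ of that of $\Hn$,
and therefore
\[
 |L\eta|\le C\int_0^\infty e^{\lambda t}e^{-t\Delta_0}|\eta|\,dt .
\]
For $u=e^{-t\Delta_0}|\eta|$ we have the standard computation
\[
 \frac d{dt}\|u\|_p^p=-\frac4{p'}\|\nabla u^{p/2}\|_2^2
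 \le-\frac{4\lambda_0}{p'}\|u\|_p^p .
\]
Thus $\|u\|_p\le e^{-4\lambda_0t/pp'}\|\eta\|_p$, and
$\|L\eta\|_p\le C\sigma^{-1}\|\eta\|_p$. Write
$\tilde\eta=\sum_\gamma\gamma^*\eta_0$ with $\eta_0\in\dcal_m(\Hn)$. The same
domination shows that the series obtained by applying $k_m$ term by term to
$\tilde\eta$ and to $\Delta\tilde\eta$ converge absolutely in $L^1_{\rm loc}$.
Hence $\Delta L\eta=L\Delta\eta=\eta$.

Next, raise to the power $p$ the interior elliptic estimate on the balls
$B(x,1)\subset B(x,2)$ of $\Hn$, and integrate it over $x$ in a fundamental
domain. For a $\Gamma$-invariant $F\ge0$ one has
$\int_M\int_{B(x,\rho)}F=\operatorname{vol}(B_\rho)\int_MF$. So for smooth
forms on $M$
\[
 \|v\|_{p,s+2}\le C(n,p,s)\big(\|\Delta v\|_{p,s}+\|v\|_p\big),
\]
whatever the injectivity radius. In particular
$\|L\eta\|_{p,s+2}\le C(1+\sigma^{-1})\|\eta\|_{p,s}$.

Finally, convolve cut-off functions of $M$, lifted to $\Hn$, with a fixed
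smooth radial kernel of compact support and mass one. This gives
$\chi_j\in\dcal_0(M)$, equal to $1$ on sets exhausting $M$, whose covariant
derivatives of each order are bounded uniformly in $j$. Then
$\chi_jL\eta\to L\eta$ in the norm $\|\cdot\|_{p,s+2}$, so
$L\eta\in H^{s+2}_{m,p}(M)$. By density, $L$ extends to an inverse of $\Delta$.
\end{proof}

\vspace{.3cm}

\noindent{\bf 4.3.} We close with two comments. First, the constant $c_l$ given
by the proof is very small. We do not know whether $\lambda_0/n^2$ must tend to
$\frac14$ for free groups as $n\to\infty$, nor whether the restriction
$n\ge2l$ is optimal for $l>2$.

Second, if the dimension is allowed to be large, the construction of section~3
needs no randomness and produces Kleinian groups. Recall that a right-angled
Coxeter group is Gromov hyperbolic exactly when it has no squares \cite{Da}.

\begin{proposition}
Every Gromov hyperbolic right-angled Coxeter group acts properly and convex
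cocompactly on $\Hn$ for some $n$.
\end{proposition}

\begin{proof}
We may assume $W$ infinite. Given $L_0$, let $x\mapsto\bar x$ be a homomorphism
onto a finite group $\overline W$ which is injective on the ball of radius
$2L_0$. Let $\Rbb^k$ have the orthonormal basis $e_{\bar x}$,
$\bar x\in\overline W$. Let $W$ permute this basis by conjugation and fix
$V_0$; this defines a representation $\pi$ on $V$ which fixes $o$. Take
$\omega_\rho=e_{\bar\rho}$ and $\theta^2=\frac12$. Then
$D_{x^{-1}\omega}(y)=\pi(x)D_\omega(y)\pi(x)^{-1}$, so
$x\mapsto D_\omega(x)\pi(x)$ is a homomorphism. Its orbit map is
$x\mapsto D_\omega(x)o$.

Along a reduced word of length at most $L_0$ the vectors $\omega_{\rho_t}$ are
mutually orthogonal. Hence $b=0$ at each step of the sequence $x^t$ considered
in Theorem~\ref{crumple}. By \eqref{step}, $x_0$ is replaced by $x_0-a$, and
$h^2=-\la x_0,x_0\ra$ increases by $\|a\|^2$. If a block of $r$ steps starts at
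$x_0$, then $\|\Pi_{i_t}x_0\|\le C\sum_{j\le t}\|a_j\|$. So \eqref{window} and
$h\le H$ show that $h^2$ is multiplied by at least $1+1/C$ in each block.

It follows that $|x|/C-C\le d(o,D_\omega(x)o)\le C|x|$ for $|x|\le L_0$, with
$C$ independent of $L_0$ and $n$. The hyperbolicity constant of $\Hn$ does not
depend on $n$ either. For $L_0$ large, the local-to-global principle for
quasi-geodesics \cite[Ch.~3]{CDP} shows that the orbit map is a quasi-isometric
embedding, which is the assertion.
\end{proof}

\end{document}
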